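\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[1]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\Rev}{R_{\mathrm{even}}}
\newcommand{\Rod}{R_{\mathrm{odd}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Var}{Var}
\title[On the current in the half-filled SSEP]{On the large deviations of the current in the half-filled symmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a formula of Derrida and Gerschenfeld [J.~Stat.\ Phys.\ \textbf{137} (2009), 978--1000] for the large deviations of the current in the symmetric simple exclusion process on $\Z$, started from an arbitrary deterministic state of density $1/2$. We also prove the formulae recently predicted by McCulloch for the half-line with a reservoir of any density, including the exponent of the probability that no particle is absorbed. These formulae had been derived from macroscopic fluctuation theory. Our proof writes the generating function of the current, for a suitable initial state, as a limit of six-vertex partition functions with reflecting boundaries. The partition function is a Pfaffian for the line, and a product of two Pfaffians for the half-line. Both cases lead to the same Fredholm determinant, whose traces are return probabilities of a critical branching process. Real-rootedness and a monotone coupling then give the result for all values of the counting parameter and all of the initial states.
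\end{abstract}
\maketitle

\section{Preliminaries}
In the symmetric simple exclusion process (SSEP) in one dimension, the net number of particles which cross a bond in time $T$ has large deviations on the scale $\sqrt T$. These depend on how the system was prepared, however large $T$ may be. For a Bernoulli product state, known as the annealed case, they were computed by Derrida and Gerschenfeld~\cite{DG1} using the Bethe ansatz.

Much less is known for a deterministic initial state, the quenched case. Derrida and Gerschenfeld~\cite{DG2} found that, at density $1/2$, the quenched cumulant generating function should be the annealed one divided by $\sqrt2$. McCulloch~\cite{McC} has recently treated the half-line coupled to a reservoir, again at density $1/2$, and obtained from his solution the probability that an absorbing target is never reached. Both derivations are made within macroscopic fluctuation theory (MFT), and rest on a saddle point of a hydrodynamic action. We know of no earlier proof of either formula for the particle system, and the purpose of this paper is to prove both.

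Our starting point is that a state built from two-site blocks acts as a reflecting boundary for the six-vertex model, a fact familiar from quantum quenches~\cite{PPV}. The resulting partition functions are evaluated by the method of Korepin~\cite{Kor} and Izergin~\cite{Iz}, in the form developed for reflecting boundaries by Kuperberg~\cite{Kup}. Pfaffians of the type which arise here are known from~\cite{Kup,BWZ} and from half-space exclusion processes~\cite{BBCW,He}, and products of two Pfaffians also occur in~\cite{Kup}. A particular feature of our treatment of the half-line is that the reservoir is represented by an involution, which is not a stochastic matrix. This makes the partition function factorize. The price is one extra term in the continuous-time limit, which turns out to be exponentially small.

The paper is arranged as follows. Sections~\ref{defs} and~\ref{gfs} contain the definitions, and Section~\ref{results} contains the main theorems and a list of earlier results. The line, which is the easier case, is treated in Section~\ref{line}, where the tools common to both cases are also set up. The half-line is treated in Section~\ref{half}. Some consequences and open questions are collected in Section~\ref{discuss}.

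\subsection{Definitions}\label{defs}
A configuration $\eta$ assigns a content $\eta(x)\in\{0,1\}$ to each site $x$. We use the stirring construction of the SSEP.
\begin{itemize}
\item On the \emph{line}, the set of sites is $\Z$. Each bond $\{x,x+1\}$ has an independent Poisson clock of rate $1$, and when this rings the contents of $x$ and $x+1$ are exchanged.
\item On the \emph{half-line}, the sites are $1,2,\ldots$, and the same rule applies to each bond with $x\ge1$. When the clock of the bond $\{0,1\}$ rings, the content of site $1$ is discarded and replaced by an independent Bernoulli variable of mean $r$. Here $r\in[0,1]$ is the density of the reservoir.
\end{itemize}
The configuration at time $T$ is denoted $\eta_T$.

A deterministic state is called \emph{half-filled} if $L^{-1}\sum_{x=1}^L\eta_0(x)\to\frac12$ as $L\to\infty$ and, on the line, also $L^{-1}\sum_{x=1}^L\eta_0(-x)\to\frac12$.

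For $\gamma\in[0,1]$, let $\rho_\pm=(1\pm\sqrt\gamma)/2$. An \emph{alternating state} with parameter $\gamma$ on the half-line has independent contents, of mean $\rho_+$ on the sites of one parity and $\rho_-$ on the others. Thus $\gamma=1$ gives $1010\ldots$ or $0101\ldots$, and $\gamma=0$ gives the Bernoulli state of density $1/2$.

The exact formulae will be obtained for auxiliary \emph{block states}, in which different blocks are independent.
\begin{itemize}
\item On the line, each block $\{2j-1,2j\}$ contains exactly one particle, placed uniformly at random.
\item On the half-line, each block $\{2j,2j+1\}$, $j\ge0$, contains two independent Bernoulli variables of means $\rho_+$ and $\rho_-$, in uniformly random order. The content of site $0$ takes no part in the dynamics.
\end{itemize}

\subsection{Currents and generating functions}\label{gfs}
Let $Q_T(x)$ be the net number of particles which have crossed the bond $\{x,x+1\}$ from left to right by time $T$. The \emph{current} is $Q_T=Q_T(0)$, and the \emph{height function} is
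\[H_T(x)=Q_T(x)-\sum_{y=1}^x\eta_0(y),\]
where the sum means $-\sum_{y=x+1}^0\eta_0(y)$ if $x<0$. Then $H_T(0)=Q_T$ and $H_T(x-1)-H_T(x)=\eta_T(x)$. For the block state on the half-line, we also set
\[\widehat Q_T=Q_T+B-\eta_0(0),\]
where $B$ is an independent Bernoulli variable of mean $r$.

On the line, let $X_T$ be the position at time $T$ of the particle which starts as the rightmost particle in $(-\infty,0]$, with the order of the particles preserved. Then $X_T>x$ if and only if $H_T(x)\ge1$.

For $\lambda\in\R$, define
\begin{align}
\label{phi}\varphi(\lambda)&=\frac1{\pi\sqrt2}\int_\R\log\bigl(1+\sinh^2(\lambda/2)\,e^{-k^2}\bigr)\,dk,\\
\label{psi}\psi(\lambda)&=\frac1{2\pi}\int_\R\log\bigl(1-c_1e^{-k^2}+c_2e^{-2k^2}\bigr)\,dk,
\end{align}
where
\[h=(1-e^{-\lambda})(1-r+re^\lambda),\qquad c_1=2(1-2r)h-(1-\gamma)h^2,\qquad c_2=\gamma h^2.\]
As noted in~\cite{McC},
\begin{equation}\label{pos}
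1-c_1y+c_2y^2=\bigl(1-(1-2r)hy\bigr)^2+4r(1-r)h^2y^2+(1-\gamma)h^2y(1-y).
\end{equation}
This is positive for $0\le y\le1$, since $h<1$ if $r=0$ and $h>-1$ if $r=1$. Hence $\varphi$ and $\psi$ are real analytic on $\R$. We shall use the expansion
\begin{equation}\label{Li}
\frac1\pi\int_\R\log\bigl(1-\omega e^{-k^2}\bigr)\,dk=-\sum_{n\ge1}\frac{\omega^n}{n\sqrt{\pi n}}=-\frac{\Li_{3/2}(\omega)}{\sqrt\pi},\qquad|\omega|\le1.
\end{equation}

Finally, let $p_k(\tau)=e^{-\tau}\tau^k/k!$ for $k\ge0$, and $p_{-1}=0$. For $t\ge0$, define a matrix indexed by $k,l\ge0$, and its Fredholm determinant, by
\begin{align}
\label{Gamma}\Gamma_t(k,l)&=\frac12\int_0^t\bigl(p_k(\tau)+p_{k-1}(\tau)\bigr)p_l(\tau)\,d\tau+\frac12\,\delta_{k0}\bigl(\delta_{l0}-p_l(t)\bigr),\\
D_t(\omega)&=\det(I-\omega\Gamma_t).
\end{align}
The entries decay faster than geometrically, so $D_t$ is an entire function.

\subsection{The formulae of Derrida and Gerschenfeld and of McCulloch}\label{results}
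Our main results are the following two theorems.

\begin{theorem}\label{thm1}
For the SSEP on the line, started from any half-filled deterministic state,
\begin{equation}\label{main1}
\lim_{T\to\infty}T^{-1/2}\log\E\,e^{\lambda Q_T}=\varphi(\lambda)\qquad\text{for all }\lambda\in\R.
\end{equation}
The variables $Q_T/\sqrt T$ satisfy a large deviation principle with speed $\sqrt T$ and rate function $\varphi^*(j)=\sup_\lambda(\lambda j-\varphi(\lambda))$. Furthermore, for any $c\ge0$,
\begin{equation}\label{tagged}
\lim_{T\to\infty}T^{-1/2}\log\Prob\bigl(\pm X_T>c\sqrt T\bigr)=-\varphi^*(c/2).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Consider the SSEP on the half-line, with any $r\in[0,1]$. Let the initial state be an alternating state with parameter $\gamma$, or any half-filled deterministic state, in which case take $\gamma=1$. Then
\begin{equation}\label{main2}
\lim_{T\to\infty}T^{-1/2}\log\E\,e^{\lambda Q_T}=\psi(\lambda)\qquad\text{for all }\lambda\in\R,
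\end{equation}
and $Q_T/\sqrt T$ satisfies a large deviation principle with speed $\sqrt T$ and rate function $\psi^*$. If $r=0$ and the initial state is alternating, then the probability that no particle has been absorbed satisfies
\begin{equation}\label{survival}
\lim_{T\to\infty}T^{-1/2}\log\Prob(Q_T=0)=-\frac{\zeta(3/2)+\Li_{3/2}(\gamma)}{2\sqrt\pi}.
\end{equation}
\end{theorem}

The earlier work on these statements can be summarized as follows.
\begin{itemize}
\item\textit{Line, annealed.} For a Bernoulli state of density $1/2$, the limit in~\eqref{main1} is $\sqrt2\,\varphi$. This is a case of the result of~\cite{DG1}. Imamura, Mallick and Sasamoto~\cite{IMS} extended that solution to the tagged particle.
\item\textit{Line, quenched.} Sethuraman and Varadhan~\cite{SV} proved large deviation principles for the current and the tagged particle, with rate functions given by variational problems. Formula~\eqref{main1} was obtained in~\cite{DG2} from a symmetry of the optimal profile in MFT. The corresponding prediction for the tagged particle is due to Sadhu and Derrida~\cite{SD}.
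\item\textit{Half-line, $\gamma=0$.} This annealed case was found within MFT by Grabsch, Moriya, Mallick, Sasamoto and B\'enichou~\cite{GMMSB}.
\item\textit{Half-line, $\gamma=1$, $r=1/2$.} This case was obtained within MFT by Sharma, Saha, Jangid and Sadhu~\cite{SSJS}, by a reduction to the line.
\item\textit{Half-line, $\gamma$ and $r$ arbitrary.} Formulae~\eqref{main2} and~\eqref{survival} are due to McCulloch~\cite[Eqs.~(2) and~(5)]{McC}, who solved the MFT equations by inverse scattering. The survival problem had previously been studied within MFT by Meerson, Vilenkin and Krapivsky~\cite{MVK}.
\end{itemize}
None of these results is used in our proofs.

\section{The line}\label{line}
Theorem~\ref{thm1} will be deduced from four propositions. The last three will be needed again for the half-line, so Propositions~\ref{strip} and~\ref{compare} are stated for both geometries.

\begin{proposition}\label{exactline}
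For the block state on the line, and any $T\ge0$ and $\lambda\in\C$,
\[\bigl(\E\,e^{\lambda Q_T}\bigr)^2=D_{2T}\bigl(-\sinh^2(\lambda/2)\bigr).\]
\end{proposition}

\begin{proposition}\label{traces}
For each $n\ge1$, $\ \lim_{t\to\infty}t^{-1/2}\tr\Gamma_t^n=(\pi n)^{-1/2}$.
\end{proposition}

\begin{proposition}\label{strip}
Let $X$ be $Q_T$ for the block state on the line, or $\widehat Q_T$ for the block state on the half-line. Then $\log\E\,e^{\lambda X}$ extends analytically to the strip $|\mathrm{Im}\,\lambda|<\pi$. On each compact subset $K$ of the strip, its modulus is at most $C_K(|\E X|+\Var X)$, where $C_K$ depends only on $K$.
\end{proposition}

\begin{proposition}\label{compare}
Consider two initial states, possibly random, which are coupled so that their height functions satisfy $|H_0(x)-H'_0(x)|\le\epsilon(x)$ for a deterministic function $\epsilon(x)=o(|x|)$. Let $x_T=O(\sqrt T)$ be integers, with $x_T=0$ on the half-line. If $T^{-1/2}\log\E\,e^{\lambda H'_T(x_T)}$ has a finite limit for every real $\lambda$, then $T^{-1/2}\log\E\,e^{\lambda H_T(x_T)}$ has the same limit.
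\end{proposition}

To deduce Theorem~\ref{thm1}, first take the block state. We have $\log D_t(\omega)=-\sum_n\omega^n\tr\Gamma_t^n/n$ near $\omega=0$. Thus Propositions~\ref{exactline} and~\ref{traces}, with~\eqref{Li}, show that each Taylor coefficient of $T^{-1/2}\log\E\,e^{\lambda Q_T}$ at $\lambda=0$ converges to the corresponding coefficient of $\varphi$. In particular, the mean and variance are $O(\sqrt T)$. By Proposition~\ref{strip}, these functions form a normal family on the strip for $T\ge1$. Every limit point agrees with $\varphi$ near $0$, and hence on $\R$, since $\varphi$ is real analytic. This proves~\eqref{main1} for the block state.

For the block state and even $x$, $H_T(x)$ has the law of $Q_T-x/2$. Proposition~\ref{compare} therefore gives, for any half-filled deterministic state and any integers $x_T$ with $x_T/\sqrt T\to c\in\R$,
\[T^{-1/2}\log\E\,e^{\lambda H_T(x_T)}\to\varphi(\lambda)-\lambda c/2.\]
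Taking $x_T=0$ gives~\eqref{main1}. The limit is finite and differentiable on $\R$, so the G\"artner--Ellis theorem~\cite[Thm.~2.3.6]{DZ} gives a large deviation principle for $H_T(x_T)/\sqrt T$, with rate function $\varphi^*(\,\cdot+c/2)$. The function $\varphi^*$ is even and convex, and it is finite because $\varphi(\lambda)/|\lambda|\to\infty$. Now~\eqref{tagged} follows from the equivalence of $X_T>x$ and $H_T(x)\ge1$.

\subsection{Proof of Proposition~\ref{exactline}}\label{pf1}
In this subsection, a partition function will be defined and evaluated as a Pfaffian, after which the homogeneous and continuous-time limits will be taken.

We work in $(\C^2)^{\otimes2m}$, with basis $\ket{n_1\ldots n_{2m}}$, $n_k\in\{0,1\}$. Let $P_k$ exchange the factors $k$ and $k+1$, and define the gates
\[R_k(x)=\frac{1+xP_k}{1+x}=1-s(x)+s(x)P_k,\qquad s(x)=\frac x{1+x}.\]
These are the weights of the rational six-vertex model. They act trivially on $\ket{00}$ and $\ket{11}$, and satisfy $R_k(x)R_k(-x)=1$ and the Yang--Baxter equation
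\[R_k(x)R_{k+1}(x+y)R_k(y)=R_{k+1}(y)R_k(x+y)R_{k+1}(x).\]
For a list $w=(w_1,\ldots,w_d)$, let
\[S_k(u;w)=R_{k+d-1}(u+w_d)\cdots R_{k+1}(u+w_2)R_k(u+w_1).\]
Let $w'$ be $w$ with $w_j$ and $w_{j+1}$ interchanged. The Yang--Baxter equation, applied once and $d$ times respectively, gives
\begin{align}
\label{ex1}R_{k+j-1}(w_{j+1}-w_j)\,S_k(u;w)&=S_k(u;w')\,R_{k+j}(w_{j+1}-w_j),\\
\label{ex2}R_{k+d}(v-u)\,S_k(v;w)S_{k+1}(u;w)&=S_k(u;w)S_{k+1}(v;w)\,R_k(v-u).
\end{align}
For~\eqref{ex2}, note that
\begin{equation}\label{pairs}
S_k(v;w)S_{k+1}(u;w)=\prod_{j=d}^1R_{k+j-1}(v+w_j)R_{k+j}(u+w_j),
\end{equation}
where the term with $j=1$ acts first.

For parameters $\alpha$ and $\beta$, define
\[C(i,j)=\frac{\alpha^i\beta^j+\alpha^j\beta^i}2,\qquad\langle C\ket{n_1\ldots n_{2m}}=\prod_{j=1}^mC(n_{2j-1},n_{2j}),\]
with $0^0=1$. The $2\times2$ matrix $C$ is symmetric, and $\det C=-(\alpha-\beta)^2/4$. For odd $k$,
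\begin{equation}\label{cap}
\bra CR_{k+1}(x)R_{k+2}(y)=\bra CR_{k+1}(x)R_k(y).
\end{equation}
Indeed, $\bra CP_k=\bra CP_{k+2}=\bra C$, while each of $\bra CP_{k+1}P_k$ and $\bra CP_{k+1}P_{k+2}$ pairs the factor $k$ with $k+3$, and $k+1$ with $k+2$.

The partition function for the line is
\[Y_m(u_1,\ldots,u_m)=\bra CU_m\cdots U_1\ket{0^m1^m},\qquad U_i=S_{m-i+1}(u_i;u_m,u_{m-1},\ldots,u_{i+1}).\]

\begin{lemma}\label{Ysym}
$Y_m$ is symmetric in $u_1,\ldots,u_m$.
\end{lemma}
\begin{proof}
Let $u=u_i$, $v=u_{i+1}$, $k=m-i$, $\ell=2(m-i-1)$ and $w=(u_m,\ldots,u_{i+2})$. Then
\begin{equation}\label{UU}
U_{i+1}U_i=R_{\ell+2}(u+v)\,S_k(v;w)S_{k+1}(u;w),
\end{equation}
and the operators $U_j$ with $j>i+1$ act only on the first $\ell$ factors. Let $\Phi=U_{i-1}\cdots U_1\ket{0^m1^m}$, and let $\Phi'$ be the same vector with $u$ and $v$ interchanged. Applying~\eqref{ex1} $i-1$ times, after which the gate acts on $\ket{11}$, gives $R_{\ell+3}(u-v)\Phi=\Phi'$.

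Now substitute $\Phi=R_{\ell+3}(v-u)\Phi'$ into $Y_m$. The gate $R_{\ell+3}(v-u)$ commutes with the two operators $S$ in~\eqref{UU}, and~\eqref{cap} converts it to $R_{\ell+1}(v-u)$. By~\eqref{ex2}, this gate interchanges $u$ and $v$ in those two operators, and emerges on their right as $R_k(v-u)$. Finally, $R_k(v-u)\Phi'=\Phi'$, since the factors $k$ and $k+1$ of $\Phi'$ are still in the state $\ket{00}$.
\end{proof}

For even $m$, define the skew-symmetric matrix
\[N_\omega=\left(\frac{u_i-u_j}{u_i+u_j}-\omega\,\frac{u_i-u_j}{1+u_i+u_j}\right)_{1\le i,j\le m},\qquad\text{and let}\quad\Pi_m(\omega)=\frac{\Pf N_\omega}{\Pf N_0},\]
with $\Pi_0=1$. Schur's identity states that $\Pf N_0=\prod_{i<j}(u_i-u_j)/(u_i+u_j)$. We write
\[\Delta=\prod_{i<j}(1+u_i+u_j),\qquad\kappa=\prod_{j=3}^ms(u_1+u_j)\,s(u_2+u_j).\]
In all recursions, functions with subscript $m-2$ have arguments $u_3,\ldots,u_m$. The value of a function \emph{at infinity} will mean its limit when generic $u_1,\ldots,u_m$ are multiplied by a common factor tending to $\infty$.

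\begin{lemma}\label{Pi}
$\Delta\,\Pi_m(\omega)$ is a symmetric polynomial of degree at most $m-1$ in each $u_i$. Furthermore:
\begin{enumerate}
\item[(a)] $\Pi_m(\omega)=\Pi_{m-2}(\omega)$ at $u_1+u_2=0$.
\item[(b)] $(1+u_1+u_2)\,\Pi_m(\omega)=\omega\kappa\,\Pi_{m-2}(\omega)$ at $u_1+u_2=-1$.
\item[(c)] $\Pi_m(\omega)=(1-\omega)^{m/2}$ at infinity.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\Delta\prod_{i<j}(u_i+u_j)\Pf N_\omega$ is an antisymmetric polynomial. It has degree at most $2(m-1)$ in $u_1$, since the entries of $N_\omega$ are bounded as $u_1\to\infty$. Dividing by $\prod_{i<j}(u_i-u_j)$ gives the first statement.

In (a) and (b), only the terms of $\Pf N_\omega$ which contain the entry $(1,2)$ survive. The product
\[\prod_{j\ge3}\frac{(u_1+u_j)(u_2+u_j)}{(u_1-u_j)(u_2-u_j)}\]
equals $1$ in case (a) and $\kappa$ in case (b), and both statements follow. For (c), $N_\omega$ tends to $(1-\omega)N_0$.
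\end{proof}

\begin{lemma}\label{Yeval}
For even $m$ and $\alpha\beta\ne0$,
\[Y_m=(\alpha\beta)^{m/2}\,\Pi_m(\omega),\qquad\text{where}\quad\omega=-\frac{(\alpha-\beta)^2}{4\alpha\beta}.\]
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Each sum $u_i+u_j$ occurs in exactly one gate, so $\Delta Y_m$ is a polynomial of degree at most $m-1$ in each variable.

Take $i=1$ in~\eqref{UU}, multiply by $1+u_1+u_2$, and set $u_1+u_2=-1$. The gate $R_{2m-2}$ becomes $1-P_{2m-2}$, and the last two factors are in the state $\ket{11}$ when it acts. If the two preceding factors are in the state $\ket{nn'}$, then the last two blocks have weight
\[C(n,n')C(1,1)-C(n,1)C(n',1)=\delta_{n0}\,\delta_{n'0}\det C.\]
Thus the product~\eqref{pairs} must carry both of the $0$'s on which it starts past all of the $1$'s. The factor $k+j-1$ is not touched after the $j$th pair of gates in~\eqref{pairs}, so this forces every gate to act as an exchange. The total weight of these exchanges is $\kappa$. Hence
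\[(1+u_1+u_2)\,Y_m=\kappa\,(\det C)\,Y_{m-2}\qquad\text{at }u_1+u_2=-1.\]
By Lemmas~\ref{Ysym} and~\ref{Pi} and induction, the polynomial $\Delta(Y_m-(\alpha\beta)^{m/2}\Pi_m(\omega))$ is divisible by $\Delta$. The bound on degrees shows that the quotient is constant. At infinity every gate is an exchange, so $Y_m=C(0,1)^m=(\alpha\beta(1-\omega))^{m/2}$. By Lemma~\ref{Pi}(c), the constant is $0$.
\end{proof}

For the homogeneous limit, we factorize the kernel and describe the resulting matrix by the generating function of its entries. This technique was applied to the Izergin--Korepin determinant by Behrend, Di Francesco and Zinn-Justin~\cite{BDZ}.

\begin{lemma}\label{homog}
Let $u_1=\cdots=u_m=t/(2m)$. Then, for any $\omega\in\C$, $\Pi_m(\omega)^2\to D_t(\omega)$ as $m\to\infty$ through even integers.
\end{lemma}
\begin{proof}
First let the $u_i$ be distinct points of $(0,\frac14)$. The determinant of a skew-symmetric matrix of even order is unchanged if the same constant is added to all of its entries. Add $1-\omega$ to the entries of $N_\omega$ and $1$ to those of $N_0$, and divide row $i$ of each matrix by $2u_i$. This gives
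\[\Pi_m(\omega)^2=\frac{\det(A-\omega A')}{\det A},\qquad A_{ij}=\frac1{u_i+u_j},\qquad A'_{ij}=\frac{1+2u_i}{2u_i(1+u_i+u_j)}.\]
Let $f_k(u)=u^k/(1+u)^{k+1}$ for $k\ge-1$. Since $1+u+v=(1+u)(1+v)-uv$,
\[A'_{ij}=\sum_{k\ge0}\tfrac12\bigl(f_k(u_i)+f_{k-1}(u_i)\bigr)f_k(u_j).\]
Write $\langle f,g\rangle=\sum_{i,j}f(u_i)(A^{-1})_{ij}\,g(u_j)$. Then
\begin{equation}\label{fred}
\Pi_m(\omega)^2=\det(I-\omega\Gamma),\qquad\Gamma(k,l)=\tfrac12\langle f_k+f_{k-1},f_l\rangle,\quad k,l\ge0.
\end{equation}
Cauchy's determinant formula, applied to $A$ bordered by one row and one column, gives
\[\Bigl\langle\frac1{p+u},\frac1{q+u}\Bigr\rangle=\frac1{p+q}\Bigl(1-\prod_{i=1}^m\frac{(p-u_i)(q-u_i)}{(p+u_i)(q+u_i)}\Bigr).\]
Now $\sum_{k\ge0}a^kf_k(u)=p/(p+u)$ with $p=1/(1-a)$, while $f_{-1}(u)=1/u$ corresponds to $p=0$. Since $m$ is even, it follows that
\begin{equation}\label{gf}
\sum_{k,l\ge0}\Gamma(k,l)\,a^kb^l=\frac{(1+a)\bigl(1-g(a)g(b)\bigr)}{2(2-a-b)}+\frac{1-g(b)}2,
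\end{equation}
where $g(a)=\prod_{i=1}^m\frac{1-u_i(1-a)}{1+u_i(1-a)}$.

We have $g(a)g(2-a)=1$, so the right side of~\eqref{gf} is holomorphic on a neighbourhood of $|a|,|b|\le2$. Hence $\Gamma(k,l)=O(2^{-k-l})$, locally uniformly in the $u_i$, and~\eqref{fred} and~\eqref{gf} remain valid when the $u_i$ coincide.

If $u_i=t/(2m)$, then $g(a)\to e^{-t(1-a)}=\sum_kp_k(t)a^k$ locally uniformly. Since
\[\frac{1-e^{-t(2-a-b)}}{2-a-b}=\int_0^te^{-\tau(1-a)}e^{-\tau(1-b)}\,d\tau,\]
the limit of~\eqref{gf} is the generating function of $\Gamma_t$. The convergence is uniform for $|a|,|b|\le2$. Thus $\Gamma\to\Gamma_t$ in trace norm, and the determinants converge.
\end{proof}

It remains to relate $Y_m$ to the current. Let $z=e^\lambda$, and take $(\alpha,\beta)=(1,z)$, so that $\omega=-\sinh^2(\lambda/2)$ in Lemma~\ref{Yeval}. Let $\xi_T(x)=1$ if the content which starts at $x$ lies in $[1,\infty)$ at time $T$, and let $\xi_T(x)=0$ otherwise. Then
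\[Q_T=\sum_{x\le0}\eta_0(x)\,\xi_T(x)-\sum_{x\ge1}\eta_0(x)\bigl(1-\xi_T(x)\bigr).\]
Averaging over the block state gives
\begin{equation}\label{dualline}
\E\,z^{Q_T}=\E\prod_{j\le0}C\bigl(\xi_T(2j-1),\xi_T(2j)\bigr)\prod_{j\ge1}z^{-1}C\bigl(\xi_T(2j-1),\xi_T(2j)\bigr).
\end{equation}
Reversing the clocks in time shows that $\xi_T$ has the law of the SSEP at time $T$, started with exactly the sites $x\ge1$ occupied.

Let $m$ be even, set every $u_i$ equal to $T/m$, and identify the factor $k$ with the site $k-m$. Place the gate of $U_i$ on the bond $\{x,x+1\}$ in layer $x+2i-1$. This respects the order of any two gates which share a site. For $1\le n\le m-1$, layer $n$ then consists of the bonds with $x\equiv n+1\pmod2$ and $|x|<n$. The other bonds of that parity may be added to the layer, since their gates would act on $\ket{00}$ or $\ket{11}$. For the same reason, a layer of odd bonds may be added at the beginning.

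Therefore $z^{-m/2}Y_m$ is the right side of~\eqref{dualline} for a discrete-time process. This process has $m$ layers of alternating parity, and each gate is independently active, meaning that it performs an exchange, with probability $\theta=s(2T/m)$.

On a fixed interval $(-L,L]$, with $L$ even, this expectation converges to its continuous-time counterpart as $m\to\infty$, by the Lie product formula. Restricting to the interval changes nothing unless there is a chain of $L$ active gates, in increasing layers, leading outward from the bond $\{0,1\}$. This has probability at most $2\binom mL\theta^L\le2(2T)^L/L!$. The product in~\eqref{dualline} has modulus at most $\max(|z|,|z|^{-1})^{2N}$, where $N$ is the number of active gates on the bond $\{0,1\}$, and $N$ is binomial with mean at most $T$. By the Cauchy--Schwarz inequality, the error of restriction tends to $0$ as $L\to\infty$, uniformly in $m$. The same holds in continuous time.

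Hence $z^{-m/2}Y_m\to\E\,z^{Q_T}$. Proposition~\ref{exactline} now follows from Lemma~\ref{Yeval}, and Lemma~\ref{homog} with $t=2T$.

\subsection{Proof of Proposition~\ref{traces}}\label{pf2}
In this subsection, the traces will be interpreted in terms of a branching process.

Define a Markov chain $k_0,k_1,\ldots$ on the nonnegative integers as follows. Given $k_{i-1}$, let $\tau_i$ be a sum of either $k_{i-1}$ or $k_{i-1}+1$ independent standard exponential variables, the two choices being equally likely. Then let $k_i$ be Poisson with mean $\tau_i$. Write $\Prob_k$ for the law with $k_0=k$, and set
\[\Gamma_t^+(k,l)=\Prob_k(\tau_1\le t,\ k_1=l).\]
Comparison with~\eqref{Gamma} gives
\begin{equation}\label{rankone}
\Gamma_t(k,l)=\Gamma_t^+(k,l)-\tfrac12\,\delta_{k0}\,p_l(t).
\end{equation}
The rows of $\Gamma_t^+$ and $\Gamma_t$ have $\ell^1$ norms at most $1$ and $\frac32$ respectively. Expanding $\Gamma_t^n-(\Gamma_t^+)^n$ as a telescoping sum shows that its trace is bounded uniformly in $t$. It is therefore enough to consider
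\begin{equation}\label{trplus}
\tr(\Gamma_t^+)^n=\sum_{k\ge0}\Prob_k(k_n=k,\ \tau_1,\ldots,\tau_n\le t).
\end{equation}

A Poisson variable with a standard exponential mean takes the value $j$ with probability $2^{-j-1}$. So the chain is a Galton--Watson process with immigration, whose offspring law has mean $1$ and variance $2$. Under $\Prob_k$, the variable $k_n$ is a sum of $k$ independent copies of a variable of mean $1$, variance $2n$ and span $1$, plus an independent variable whose law does not depend on $k$. The local limit theorem~\cite[Sec.~XV.5]{Fel} and dominated convergence give
\[\Prob_k(k_n=k)\sim(4\pi nk)^{-1/2}\qquad\text{as }k\to\infty.\]

Fix $0<\varepsilon<1$. For $i\le n$, the variable $\tau_i$ has mean $k+i/2$ and variance $O(k+1)$. If $k\le(1-\varepsilon)t$, Chebyshev's inequality gives $\Prob_k(\tau_i>t)=O(1/t)$. Thus removing the conditions on the $\tau_i$ from all such terms changes~\eqref{trplus} by $O(1)$. Also, $\Prob_k(\tau_1\le t)$ is at most the probability that a Poisson variable of mean $t$ is at least $k$, so the terms with $k>(1+\varepsilon)t$ contribute $O(1)$. Each remaining term lies between $0$ and $\Prob_k(k_n=k)$.

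Since $\sum_{1\le k\le t}(4\pi nk)^{-1/2}\sim\sqrt{t/(\pi n)}$, letting $\varepsilon\to0$ gives
\begin{equation}\label{pluslim}
t^{-1/2}\tr(\Gamma_t^+)^n\to(\pi n)^{-1/2},
\end{equation}
and Proposition~\ref{traces} follows.

\subsection{Proof of Proposition~\ref{strip}}\label{pf3}
In this subsection, the currents will be approximated by sums of independent Bernoulli variables, as was done for central limit theorems by Liggett~\cite{Lig} and Vandenberg-Rodes~\cite{VR}.

A polynomial is \emph{stable} if it does not vanish when all of its variables lie in the open upper half-plane. Nonzero polynomials of degree at most $1$ with nonnegative coefficients are stable. For probability generating polynomials of bounded degree, stability is preserved by taking products and limits, by identifying variables, and by setting a variable equal to $1$. We also need the following result~\cite[Thm.~4.20]{BBL}.

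\begin{theorem*}[Borcea, Br\"and\'en, Liggett]
Let $F$ be a stable polynomial with nonnegative coefficients and of degree at most $1$ in each variable. Let $F'$ be obtained from $F$ by interchanging two variables. Then $(1-\theta)F+\theta F'$ is stable for $0\le\theta\le1$.
\end{theorem*}

Restrict the process to a finite interval, and mark the content of site $x$ by a variable $y_x$. A replacement at site $1$, performed with probability $\theta$, amounts to multiplying by $1-r+ry$ for a new variable $y$, applying the theorem to $y$ and $y_1$, and setting $y=1$. By the Lie product formula, both dynamics therefore preserve stability, also in the presence of spectator variables. If a stable probability generating polynomial has only one variable, then its zeros are real and nonpositive, so it is the generating polynomial of a sum of independent Bernoulli variables. We apply this in three cases.
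\begin{itemize}
\item The block state on the line has the stable generating polynomial $\prod_j(y_{2j-1}+y_{2j})/2$. On an interval consisting of whole blocks, $Q_T$ is $\sum_{x\ge1}\eta_T(x)$ minus an integer constant.
\item For the block state on the half-line, give each site the factor $\rho_\pm y_x+(1-\rho_\pm)y'_x$, where the spectator $y'_x$ marks an initial hole. Randomize each block by applying the theorem with $\theta=\frac12$ to its variables $y_x$. Run the dynamics, set $y_0=1$, set all other variables equal to $z$, and multiply by $1-r+rz$. The result is $\E\,z^{\widehat Q_T}$ times a power of $z$.
\item For a deterministic initial state, the number of particles in any given set at time $T$ has a stable generating polynomial.
\end{itemize}

Almost surely, there are arbitrarily distant bonds whose clocks have not rung by time $T$. Hence $Q_T$ and $\widehat Q_T$ agree with their finite-interval versions once the interval is large enough. They are bounded in modulus by $1$ plus the number of rings of a single clock. So their generating functions converge locally uniformly for $z\ne0$, and their moments converge.

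It now suffices to prove the bound for $X$ equal to an integer plus a sum of independent Bernoulli variables, with means $\theta_i$. With $z=e^\lambda\in\C\setminus(-\infty,0]$,
\[\log\E\,z^X=\lambda\,\E X+\sum_i\bigl(\log(1-\theta_i+\theta_iz)-\theta_i\lambda\bigr).\]
Each summand is a smooth function of $\theta_i\in[0,1]$ which vanishes at both endpoints. It is therefore bounded by $C_K\theta_i(1-\theta_i)$ for $\lambda\in K$. Since $\sum_i\theta_i(1-\theta_i)=\Var X$, Proposition~\ref{strip} follows, using Montel's theorem for the limit.

We record a consequence of the third case. Let $W$ be the number of particles in a given set at time $T$, for a deterministic initial state, and suppose that $W$ and its finite-interval versions are bounded by the number of rings of one clock. Then
\begin{equation}\label{poisbound}
\log\E\,e^{\mu W}\le(e^\mu-1)\,\E W\qquad\text{for all }\mu\in\R.
\end{equation}

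\subsection{Proof of Proposition~\ref{compare}}\label{pf4}
In this subsection, two couplings will be used, one for changes near the origin and one for distant changes.

The height function can be constructed as follows. At rate $1$ each, $H(x)$ is replaced by
\[\min\bigl(H(x-1),H(x+1)+1\bigr)\qquad\text{or by}\qquad\max\bigl(H(x-1)-1,H(x+1)\bigr).\]
On the half-line, this applies for $x\ge1$, while $H(0)$ is replaced by $H(1)+1$ at rate $r$ and by $H(1)$ at rate $1-r$. These maps are monotone and commute with the addition of constants. Using the same clocks for two initial states gives the \emph{basic coupling}, under which any inequality $H\le H'+\mathrm{const}$ is preserved in time.

Suppose that $|x_T|\le c\sqrt T$. Fix $M>c$, and let $L=\lceil M\sqrt T\rceil$. Let $\eta''_0$ agree with $\eta_0$ on $(-L,L]$ and with $\eta'_0$ elsewhere. Then $|H''_0-H'_0|\le\max_{|x|\le L}\epsilon(x)=o(\sqrt T)$ everywhere. By the basic coupling, $T^{-1/2}\log\E\,e^{\lambda H''_T(x_T)}$ has the same limit $\Lambda(\lambda)$ as for $H'$. This limit is finite and convex, and hence continuous.

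Now run $\eta$ and $\eta''$ with the same stirring clocks and replacement variables. Then $|H_T(x_T)-H''_T(x_T)|\le W$, where $W$ is defined as follows.
\begin{itemize}
\item On the line, $W=W_++W_-$. Here $W_+$ counts the contents which start in $(L,\infty)$ and end in $(-\infty,x_T]$, and $W_-$ counts those which start in $(-\infty,-L]$ and end in $(x_T,\infty)$.
\item On the half-line, $W$ counts the contents which start in $(L,\infty)$ and are discarded by time $T$. By time reversal, it has the law of the number of particles in $(L,\infty)$ for the process with $r=1$ started empty.
\end{itemize}
Each content performs a simple random walk $\Sigma$, with $\E\,\Sigma_T^2=2T$. Hence $\E(\Sigma_T-d)_+\le T/(2d)$ for $d>0$. Using the reflection principle for the half-line, we find in both cases that $\E W\le\sqrt T/(M-c)$. By~\eqref{poisbound} and the Cauchy--Schwarz inequality,
\[T^{-1/2}\log\E\,e^{\mu W}\le e^{2\mu}/(M-c)\qquad\text{for }\mu>0.\]

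For conjugate exponents $p$ and $q$, H\"older's inequality gives
\begin{align*}
\E\,e^{\lambda H_T(x_T)}&\le\bigl(\E\,e^{p\lambda H''_T(x_T)}\bigr)^{1/p}\bigl(\E\,e^{q|\lambda|W}\bigr)^{1/q},\\
\E\,e^{\lambda H''_T(x_T)/p}&\le\bigl(\E\,e^{\lambda H_T(x_T)}\bigr)^{1/p}\bigl(\E\,e^{q|\lambda|W/p}\bigr)^{1/q}.
\end{align*}
Letting $T\to\infty$ and then $M\to\infty$ shows that all limit points of $T^{-1/2}\log\E\,e^{\lambda H_T(x_T)}$ lie between $p\Lambda(\lambda/p)$ and $\Lambda(p\lambda)/p$. Letting $p\to1$ proves Proposition~\ref{compare}.

\section{The half-line}\label{half}
In this section, Theorem~\ref{thm2} will be proved along the same lines as Theorem~\ref{thm1}.

Let $\xi_T$ now denote the process on the half-line with $r=1$, started empty, and extended by $\xi_T(0)=1$. With $C$ as in Section~\ref{pf1}, define the entire function
\[\Psi_T(\alpha,\beta)=\E\prod_{j\ge0}C\bigl(\xi_T(2j),\xi_T(2j+1)\bigr).\]
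Define $\omega_+$ and $\omega_-$ by
\begin{equation}\label{omega}
\omega_++\omega_-=2\alpha+2\beta-4\alpha\beta,\qquad\omega_+\omega_-=(\alpha-\beta)^2.
\end{equation}

\begin{proposition}\label{exacthalf}
For any $T\ge0$ and $\alpha,\beta\in\C$,
\[\bigl(\Psi_T(\alpha,\beta)+\Psi_T(1-\alpha,1-\beta)\bigr)^2=D_T(\omega_+)\,D_T(\omega_-).\]
\end{proposition}

\begin{proposition}\label{lower}
For $0\le\omega\le1$, we have $D_t(\omega)>0$ and
\[\liminf_{t\to\infty}t^{-1/2}\log D_t(\omega)\ge-\Li_{3/2}(\omega)/\sqrt\pi.\]
\end{proposition}

We first deduce~\eqref{main2}. Let $\mathcal A_T$ be the set of sites $x\ge1$ whose initial content has been discarded by time $T$. By time reversal, $\mathcal A_T$ has the law of $\{x\ge1\mid\xi_T(x)=1\}$. At time $T$, exactly $|\mathcal A_T|$ of the contents present have come from the reservoir. The current is the sum of these, minus $\sum_{x\in\mathcal A_T}\eta_0(x)$. Hence, for the block state and $z=e^\lambda$,
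\[\E\,z^{\widehat Q_T}=\E\prod_{x\in\mathcal A_T\cup\{0\}}(1-r+rz)\,z^{-\eta_0(x)}=\Psi_T(\alpha,\beta),\]
where
\[\alpha=(1-r+rz)(1-\rho_++\rho_+/z),\qquad\beta=(1-r+rz)(1-\rho_-+\rho_-/z).\]
Here $(\alpha-\beta)^2=\gamma h^2$ and $\alpha+\beta-1=rz+(1-r)/z$. A short calculation then gives $\omega_++\omega_-=c_1$ and $\omega_+\omega_-=c_2$. In particular, $\omega_+^n+\omega_-^n$ is analytic in $\lambda$, and is $O(\lambda^n)$ at $\lambda=0$.

For $\lambda$ in a fixed small disc about $0$, we have $|1-\alpha|,|1-\beta|\le\frac12$. By~\eqref{poisbound},
\[|\Psi_T(1-\alpha,1-\beta)|\le\E\,2^{-|\mathcal A_T|}\le e^{-\E|\mathcal A_T|/2}\le e^{-c\sqrt T}\]
for some $c>0$ and all $T\ge1$, since $\E|\mathcal A_T|\ge\E(\Sigma_T)_+$. Thus this term has Taylor coefficients of size $O(e^{-c\sqrt T})$, and it vanishes at $\lambda=0$. The Taylor coefficients of $\E\,e^{\lambda\widehat Q_T}$ grow at most polynomially in $T$. So omitting this term changes each Taylor coefficient of the logarithm by $o(1)$.

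Propositions~\ref{exacthalf} and~\ref{traces}, with~\eqref{Li}, now show that the Taylor coefficients of $T^{-1/2}\log\E\,e^{\lambda\widehat Q_T}$ converge to those of $\psi$. As in Section~\ref{line}, Proposition~\ref{strip} gives convergence for all real $\lambda$. Since $|\widehat Q_T-Q_T|\le1$, this proves~\eqref{main2} for the block state.

An alternating state, extended to site $0$, becomes the block state when each block is put in random order. This changes the initial height function by at most $2$. A half-filled deterministic state has height function within $o(x)$ of that of the block state with $\gamma=1$. Proposition~\ref{compare} therefore gives~\eqref{main2} in both cases, and the large deviation principle follows from the G\"artner--Ellis theorem.

We next deduce~\eqref{survival}, so let $r=0$. Then $\Prob(Q_T=0)\le\E\,e^{\lambda Q_T}$ for all $\lambda>0$. As $\lambda\to\infty$, we have $h\to1$, and the polynomial~\eqref{pos} tends to $(1-y)(1-\gamma y)$ while remaining between $(1-y)^2$ and $1+y$. By dominated convergence and~\eqref{Li}, $\psi(\lambda)$ tends to the right side of~\eqref{survival}. This gives the upper bound.

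For the lower bound, let $\eta_0$ be the alternating state. Form a block state $\eta'_0$ by writing $\eta_0(2j+1)$ and $\eta_0(2j+2)$ in random order on the block $\{2j,2j+1\}$, for each $j\ge0$. If $\eta'_0(0)=0$, then $H_0\ge H'_0$, and the basic coupling gives $0\ge Q_T\ge Q'_T$. Hence
\[\Prob(Q_T=0)\ge\Prob\bigl(\eta'_0(0)=0,\ Q'_T=0\bigr)=\E\prod_{x\in\mathcal A_T\cup\{0\}}\bigl(1-\eta'_0(x)\bigr)=\Psi_T(\rho_-,\rho_+).\]
For $(\alpha,\beta)=(\rho_-,\rho_+)$, the two terms in Proposition~\ref{exacthalf} are equal, and $\{\omega_+,\omega_-\}=\{1,\gamma\}$. Thus
\begin{equation}\label{survexact}
\Psi_T(\rho_-,\rho_+)=\tfrac12\sqrt{D_T(1)\,D_T(\gamma)},
\end{equation}
and Proposition~\ref{lower} gives the lower bound in~\eqref{survival}.

\subsection{Proof of Proposition~\ref{exacthalf}}\label{pf5}
In this subsection, we follow the steps of Section~\ref{pf1}, with the addition of a reflecting wall.

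Let $\sigma$ be the involution which acts on the first tensor factor by
\[\sigma\ket0=2\ket1-\ket0,\qquad\sigma\ket1=\ket1.\]
The operator $\sigma P_1\sigma$ equals $(\sigma\otimes\sigma)P_1$, and so commutes with $P_1$. Hence
\begin{equation}\label{wall}
\sigma R_1(x)\sigma\ \text{ commutes with }R_1(y)\text{ for all }x\text{ and }y.
\end{equation}
The partition function for the half-line is
\begin{gather*}
Z_m(u_1,\ldots,u_m)=\bra CV_m\cdots V_1\ket{0^{2m}},\\
V_i=S_1(u_i;u_{i+1},\ldots,u_m,u_m,\ldots,u_{i+1})\,\sigma.
\end{gather*}

\begin{lemma}\label{Zsym}
$Z_m$ is symmetric in $u_1,\ldots,u_m$.
\end{lemma}
\begin{proof}
Let $u=u_i$, $v=u_{i+1}$ and $\ell=2(m-i-1)$, and let $w$ be the list $(u_{i+2},\ldots,u_m,u_m,\ldots,u_{i+2})$. Then
\begin{equation}\label{VV}
V_{i+1}V_i=R_{\ell+2}(u+v)\,S_1(v;w)S_2(u;w)\,\sigma R_1(u+v)\sigma.
\end{equation}
The list in each earlier operator $V_j$ contains a first pair $(u,v)$ and a second pair $(v,u)$. By~\eqref{ex1}, applying $R_1(v-u)$ to the vector $V_{i-1}\cdots V_1\ket{0^{2m}}$ reverses all of the first pairs, and applying $R_{\ell+3}(u-v)$ reverses all of the second pairs.

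Insert $R_{\ell+3}(v-u)R_{\ell+3}(u-v)=1$ to the right of~\eqref{VV}. The second gate reverses the second pairs. The first gate is moved to the left, and is converted to $R_{\ell+1}(v-u)$ by~\eqref{cap}. By~\eqref{ex2}, it then interchanges $u$ and $v$ in the two operators $S$, and emerges as $R_1(v-u)$. It passes through the wall by~\eqref{wall}, and finally reverses the first pairs.
\end{proof}

\begin{lemma}\label{Zeval}
For even $m$, $\ Z_m=\Pi_m(\omega_+)\,\Pi_m(\omega_-)$.
\end{lemma}
\begin{proof}
We again use induction on $m$. Each sum $u_i+u_j$ occurs in exactly two gates, so $\Delta^2Z_m$ is a polynomial of degree at most $2(m-1)$ in each variable. Take $i=1$ in~\eqref{VV}.

If $u_1+u_2=0$, then $\sigma R_1(0)\sigma=1$, so $V_2V_1$ fixes $\ket{0^{2m}}$. Since $C(0,0)=1$, this gives $Z_m=Z_{m-2}$.

Now multiply by $(1+u_1+u_2)^2$, and set $u_1+u_2=-1$. The wall produces the vector
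\[\sigma(1-P_1)\sigma\ket{00}=2\ket{10}+2\ket{01}-4\ket{11}.\]
At the other end, the last two factors are in the state $\ket{00}$ when $1-P_{2m-2}$ acts. If the two preceding factors are in the state $\ket{nn'}$, then the last two blocks have weight
\[C(n,n')C(0,0)-C(n,0)C(n',0)=\delta_{n1}\,\delta_{n'1}\det C.\]
So only the term $-4\ket{11}$ contributes, and every gate in~\eqref{pairs} must act as an exchange. Each of $u_3,\ldots,u_m$ occurs twice in $w$, so these exchanges have weight $\kappa^2$. Since $-4\det C=\omega_+\omega_-$,
\[(1+u_1+u_2)^2Z_m=\omega_+\omega_-\,\kappa^2\,Z_{m-2}\qquad\text{at }u_1+u_2=-1.\]

By Lemma~\ref{Pi}, the product $\Pi_m(\omega_+)\Pi_m(\omega_-)$ obeys the same two recursions and the same bound on degrees. By Lemma~\ref{Zsym} and induction, the polynomial $\Delta^2(Z_m-\Pi_m(\omega_+)\Pi_m(\omega_-))$ is therefore divisible by $\Delta\prod_{i<j}(u_i+u_j)$, with a constant quotient. This constant is the value of $Z_m-\Pi_m(\omega_+)\Pi_m(\omega_-)$ at infinity. There, every gate is an exchange, so
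\[Z_m=\bigl(2C(1,0)-C(0,0)\bigr)^m=(\alpha+\beta-1)^m.\]
By~\eqref{omega}, $(1-\omega_+)(1-\omega_-)=(\alpha+\beta-1)^2$. Lemma~\ref{Pi}(c) now shows that the constant is $0$.
\end{proof}

For example, $Z_2=(1-\omega_+s)(1-\omega_-s)$, where $s=s(u_1+u_2)$.

Now set every $u_i$ equal to $T/(2m)$, and let $\theta=s(T/m)$. Place the operator $\sigma$ of $V_i$ in layer $2i$, and its gate $R_k$ in layer $2i+k$. As in Section~\ref{pf1}, this respects the order of the operators, and each layer may be completed by gates which act on $\ket{00}$. Let $\Rev$ and $\Rod$ be the products of the gates $R_k(T/m)$ over even and odd $k\ge1$. Since $\sigma$ commutes with $\Rev$,
\begin{align}
\notag Z_m&=\bra C(\sigma\Rev\Rod)^m\ket{00\ldots}\\
\label{circuit}&=\bra C\bigl(\Rev\,(\sigma\Rod\sigma)\,\Rev\Rod\bigr)^{m/2}\ket{00\ldots}.
\end{align}

The last expression is an average over patterns in which each gate is independently active with probability $\theta$. An inactive gate is the identity, and an active gate is either $P_k$ or $\sigma P_1\sigma$. The latter has $\ell^1$ operator norm at most $9$, and changes the number of $1$'s by at most $2$. So a pattern with $N$ active gates on the first bond contributes at most $(3\max(1,|\alpha|,|\beta|))^{2N}$ in modulus. Here $N$ is binomial with mean at most $T$.

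Keeping only the first $L$ factors, with $L$ even, has no effect unless there are active gates on the bonds $1,\ldots,L$ in increasing layers. This has probability at most $\binom{2m}L\theta^L\le(2T)^L/L!$. Thus the error of this restriction tends to $0$ as $L\to\infty$, uniformly in $m$.

For fixed $L$, the Lie product formula shows that~\eqref{circuit} converges to $\bra Ce^{T\mathcal L}\ket{0^L}$, where
\[\mathcal L=\tfrac12(P_1+\sigma P_1\sigma)-1+\sum_{k=2}^{L-1}(P_k-1).\]
Let $\ket d=\ket0-\ket1$. The spectral projections of $\sigma$ have rank one, and are
\[F_+=\ket1\bigl(\bra0+\bra1\bigr),\qquad F_-=\ket d\bra0.\]
Consequently, on the first two factors,
\[\tfrac12(P_1+\sigma P_1\sigma)=F_+\otimes F_++F_-\otimes F_-.\]
We split the first factor of the initial vector as $\ket0=\ket1+\ket d$, and identify the factor $k$ with the site $k-1$.

On vectors whose first factor is $\ket1$, the operator $\mathcal L$ stirs the remaining factors, and resets the second factor to $\ket1$ at rate $1$. This is the forward generator of $\xi_T$. So the first part of the initial vector contributes the finite-interval version of $\Psi_T(\alpha,\beta)$.

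For the second part, let $J$ be the involution of $\C^2$ given by $J\ket0=\ket0$ and $J\ket1=\ket d$. Then $JF_+J=F_-$, so $J^{\otimes L}$ commutes with $\mathcal L$. It maps $\ket{10\ldots0}$ to $\ket{d0\ldots0}$. Also, $(\bra0+\alpha\bra1)J=\bra0+(1-\alpha)\bra1$. Hence the second part contributes the finite-interval version of $\Psi_T(1-\alpha,1-\beta)$.

The number of particles of $\xi_T$ is at most $1$ plus the number of rings of one clock, so we may let $L\to\infty$ by dominated convergence. This gives
\[\lim_{m\to\infty}Z_m=\Psi_T(\alpha,\beta)+\Psi_T(1-\alpha,1-\beta).\]
Proposition~\ref{exacthalf} now follows from Lemma~\ref{Zeval}, and Lemma~\ref{homog} with $t=T$.

\subsection{Proof of Proposition~\ref{lower}}\label{pf6}
In this subsection, the limit~\eqref{pluslim} will be supplemented by a bound which is uniform in $n$.

The matrix $\Gamma_t^+$ has nonnegative entries, and its row sums are at most $1-\frac12e^{-t}$. By~\eqref{rankone},
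\[D_t(\omega)=\det(I-\omega\Gamma_t^+)\Bigl(1+\frac\omega2\sum_{l\ge0}p_l(t)\,(I-\omega\Gamma_t^+)^{-1}(l,0)\Bigr).\]
For $0\le\omega\le1$, the second factor is at least $1$. Thus $D_t(\omega)>0$, and
\[\log D_t(\omega)\ge-\sum_{n\ge1}\frac{\omega^n}n\,\tr(\Gamma_t^+)^n.\]
By~\eqref{pluslim} and dominated convergence, it suffices to show that
\begin{equation}\label{unif}
\tr(\Gamma_t^+)^n\le\mathrm{const}\cdot\sqrt{t/n}\qquad\text{for all }n\ge1\text{ and }t\ge1.
\end{equation}

Let $0<\nu\le1$ and $\mu=2\cosh\nu-2$. The entries of $\Gamma_t^+$ are bounded above by those of $e^{\mu t}G$, where $G(k,l)=\E_k[e^{-\mu\tau_1};\,k_1=l]$. With $\chi(b)=1/(2+\mu-b)$,
\[\sum_lG(k,l)\,b^l=\frac{1+\chi(b)}2\,\chi(b)^k.\]
Let $\chi_j$ be the $j$th iterate of $\chi$. Iterating the last equation, extracting the diagonal entries and summing over $k$ gives
\[\tr G^n=\oint_{|b|=1}\frac{db}{2\pi i}\,\frac1{b-\chi_n(b)}\prod_{j=1}^n\frac{1+\chi_j(b)}2.\]
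The map $\chi$ takes the closed unit disc into its interior. Its fixed point there is $e^{-\nu}$, with derivative $e^{-2\nu}$. By Rouch\'e's theorem, this is the only pole inside the contour, so
\[\tr G^n=\frac{\bigl((1+e^{-\nu})/2\bigr)^n}{1-e^{-2n\nu}}.\]
Using $\mu\le2\nu^2$ and $(1+e^{-\nu})/2\le e^{-\nu/4}$, we obtain
\[\tr(\Gamma_t^+)^n\le e^{n\nu(2\nu t-1/4)}\Bigl(1+\frac1{2n\nu}\Bigr).\]
If $n\le t$, taking $\nu=(nt)^{-1/2}$ gives the bound $e^2(1+\frac12\sqrt{t/n})$. If $n>t$, taking $\nu=1/(16t)$ gives the bound $9e^{-n/(128t)}$. This proves~\eqref{unif}, and completes the proof of Proposition~\ref{lower} and of Theorem~\ref{thm2}.

\section{Discussion}\label{discuss}
We conclude with some comments on the exact identities, and on what remains open.

\subsection{Determinant formulae at finite time}
Although the main theorems concern the limit $T\to\infty$, Propositions~\ref{exactline} and~\ref{exacthalf} hold at every time. Together they show that a single function $D_t$ governs both geometries. On the line it occurs at time $2T$ and with exponent $\frac12$. Since $\log D_t$ grows like $\sqrt t$, this accounts for the factor $1/\sqrt2$ of Derrida and Gerschenfeld. On the half-line, the two polylogarithms in McCulloch's formula come from the two Pfaffians in Lemma~\ref{Zeval}.

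Similarly, McCulloch observed that the survival exponent for $\gamma=1$ is twice that for $\gamma=0$. By~\eqref{survexact}, this has an exact counterpart. For the block state conditioned on $\eta_0(0)=0$, the probability that no particle is absorbed by time $T$ is $D_T(1)$ if $\gamma=1$, and $\sqrt{D_T(1)}$ if $\gamma=0$.

\subsection{Remaining questions}
The limit~\eqref{survival} has been proved only for alternating states. For a general half-filled deterministic state, our argument gives the upper bound. The lower bound does not follow from Proposition~\ref{compare}, which does not control the probability of a single value of the current.

The quenched problem at densities other than $1/2$, raised again in~\cite{McC}, is not solved here. Our proof depends on the reflection equation~\eqref{cap}, which applies to blocks of two sites. A deterministic block of two sites has density $0$, $1/2$ or $1$, and we know of no analogue of~\eqref{cap} for longer blocks.

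\end{document}
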